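\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\lambda}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\sT}{\mathsf T}

\title{The weak coupling limit for cubic Schr\"odinger systems:\\
The inhomogeneous wave kinetic equation for long times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study systems of Schr\"odinger equations on $\R^d$, $d\ge2$, coupled by a local cubic nonlinearity of four-wave mixing type, of strength $\la\ll1$. The initial condition is Gaussian, with statistics that vary on the spatial scale $\la^{-2}$. We show that on the time scale $\la^{-2}$ the Wigner transform converges to the solution of the spatially inhomogeneous wave kinetic equation, and that the field stays locally Gaussian. This holds for as long as the kinetic solution is regular, with no smallness assumption. The dynamics contains no noise, cutoff or renormalization. Our class of systems excludes phase modulation terms, and hence the scalar cubic equation. We expand the spectra in Gaussians, so that the whole analysis of the Feynman diagrams reduces to that of one determinant.
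\end{abstract}

\section{Introduction}

We are interested in the statistics, at large times, of the weakly nonlinear Schr\"odinger system
\begin{equation}\label{nls}
i\partial_tu_a=\omega_a(-i\nabla)u_a+\frac{\la\sigma_a}{6}\sum_{a_1,a_2,a_3}\Gamma_{\bar aa_1a_2a_3}u_{a_1}u_{a_2}u_{a_3},
\qquad \omega_a(p)=\frac{|p|^2}{2m_a}+\beta_a,
\end{equation}
with $x\in\R^d$ and $0<\la\ll1$. The index $a$ runs over a finite set, and the complex conjugates are listed among the unknowns: $u_{\bar a}=\overline{u_a}$, $m_{\bar a}=-m_a\neq0$, $\beta_{\bar a}=-\beta_a$. The real numbers $m_a$ are distinct, the $\beta_a$ are real, and $\sigma_a={\rm sgn}\,m_a$. The tensor $\Gamma$ is symmetric, and conjugating all its indices conjugates its value. Thus, (\ref{nls}) is Hamiltonian.

The waves have length of order one, and their statistics vary on the scale $T:=\la^{-2}$. They are described by the Wigner transform
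\[
W_a[u](X,p)=\int_{\R^d}e^{-ip\cdot y}\,u_a\Big(TX+\frac y2\Big)\,u_{\bar a}\Big(TX-\frac y2\Big)dy .
\]
The initial fields $u_a(0)$, $m_a>0$, are independent, centered, circular Gaussian, and
\begin{equation}\label{init}
\E W[u(0)]\to f_0\quad\hbox{in ${\cal S}(\R^{2d})$, as $\la\to0$.}
\end{equation}
An example is $u_a(0,x)=(2\pi)^{-d/2}\int e^{ip\cdot x}\phi_a(\la^2x,p)dB_a(p)$, with Schwartz functions $\phi_a$ and complex white noises $dB_a$. Then $f_{0,a}=|\phi_a|^2$.

Wave turbulence theory \cite{ZLF} predicts that at the time $t=\tau T$ the Wigner transform is close to the solution of the wave kinetic equation
\begin{equation}\label{wke}
\partial_\tau f_a+\frac{p}{m_a}\cdot\nabla_Xf_a=\int_0^\infty\cQ_s[f]_a\,ds,\qquad f(0)=f_0,
\end{equation}
where
\begin{align}
\cQ_s[f]_a(X,p)=\frac13\sum_{a_1,a_2,a_3}&|\Gamma_{\bar aa_1a_2a_3}|^2\int\cos\Big(s\Big[\omega_a(p)-\sum_{i=1}^3\omega_{a_i}(p_i)\Big]\Big)\label{Q}\\
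&\times\big[f_1f_2f_3-\sigma_af_a(\sigma_{a_1}f_2f_3+\sigma_{a_2}f_1f_3+\sigma_{a_3}f_1f_2)\big]\frac{dp_1dp_2}{(2\pi)^{2d}}.\nonumber
\end{align}
Here, $p_3=p-p_1-p_2$, $f_a=f_a(X,p)$ and $f_i=f_{a_i}(X,p_i)$. The integration in $s$ turns the cosine into $\pi$ times the usual delta function of the frequencies.

\subsubsection*{The homogeneous regime}

Most of the rigorous work concerns statistics that do not depend on $X$, when the transport term in (\ref{wke}) is absent. Lukkarinen and Spohn \cite{LuS} reached the kinetic time for equilibrium correlations on a lattice. Out of equilibrium, shorter times were treated in \cite{BGHS,CG}. Deng and Hani \cite{DH1,DH2} derived the homogeneous kinetic equation from the cubic Schr\"odinger equation on a large torus, in dimensions $d\ge3$, for small $\tau$. In \cite{DH3} they extended this to the full lifespan of the kinetic solution.

\subsubsection*{The inhomogeneous regime}

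The equation used in applications has both transport and collisions. The problem of deriving it was formulated, for anharmonic lattices, by Spohn \cite{Sp}. Ampatzoglou, Collot and Germain \cite{ACG} treated quadratic equations on $\R^d$, up to times that fall short of the kinetic time by an arbitrarily small power. The kinetic time has been reached for modified dynamics. Hannani, Rosenzweig, Staffilani and Tran \cite{HRST} add a stochastic forcing to a lattice equation, while Hani, Shatah and Zhu \cite{HSZ} replace the product in the cubic nonlinearity by a Wick product.

We know of no derivation of an inhomogeneous wave kinetic equation from a deterministic Hamiltonian PDE at any $\tau>0$. For classical particles, on the other hand, the inhomogeneous Boltzmann equation is now known to be valid for long times \cite{DHM,DJW}.

\subsection*{The main results}

We derive (\ref{wke}) from (\ref{nls}) in all dimensions $d\ge2$, on the whole lifespan of the kinetic solution.

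\subsubsection*{The nonlinearity}

Our assumption is that
\begin{equation}\label{A}
\Gamma_{a_0a_1a_2a_3}\ne0\quad\Longrightarrow\quad \sum_{i=0}^3m_{a_i}=0\quad\hbox{and}\quad m_{a_i}+m_{a_j}\neq0\ \hbox{ for all }i,j.
\end{equation}
The first condition is Galilean invariance. The second says that there are no phase modulation terms $|u_b|^2u_a$. The basic example is the four-wave mixing system
\begin{align*}
(i\partial_t-\omega_1)u_1&=\la\bar u_2u_3u_4,&(i\partial_t-\omega_3)u_3&=\la u_1u_2\bar u_4,\\
(i\partial_t-\omega_2)u_2&=\la\bar u_1u_3u_4,&(i\partial_t-\omega_4)u_4&=\la u_1u_2\bar u_3,
\end{align*}
with distinct positive masses and $m_1+m_2=m_3+m_4$. Another is third harmonic generation, with the nonlinearities $\la\bar u_1^2u_2$ and $\la u_1^3/3$, and $m_2=3m_1$.

We stress that the scalar cubic equation violates (\ref{A}). Its inhomogeneous problem, in which the mean field creates phases of order $\la^{-1}$, is not settled here.

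\subsubsection*{The kinetic solution}

We measure a function $f(X,p)$ by its expansion in modulated Gaussians. Set
\[
Vf(\xi,k,y)=\int f(X,p)\,e^{-i\xi\cdot X-iy\cdot p-|p-k|^2/2}dXdp,\qquad w(\xi,k)=(1+|\xi|+|k|)^{4d+4},
\]
and, with a maximum over the components understood,
\[
\|f\|=\int|Vf|\,w\,d\xi dkdy,\qquad \|f\|'=\sup_\xi\int|Vf|\,w\,dkdy .
\]
The first norm defines a Banach space $\cX$, a weighted version of the Feichtinger algebra \cite{F} in the variable $p$. Schwartz functions are dense in $\cX$. The free transport
\[
(\sT_\tau f)_a(X,p)=f_a(X-\tau p/m_a,p)
\]
preserves both norms, and is strongly continuous on $\cX$.

We will see that $\cQ_s$ is trilinear on $\cX$, with norm at most $C(1+s^2)^{-1}$. Hence, (\ref{wke}) has a unique maximal mild solution $f\in C([0,\tau_{\max});\cX)$. In particular, $\tau_{\max}$ is at least the lifespan of the solution in the Schwartz class.

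\subsubsection*{The convergence}

\begin{theorem}\label{thm1}
Let $d\ge2$, assume (\ref{init}) and (\ref{A}), and let $0<\tau_*<\tau_{\max}$. For small $\la$, there is an event $\cE_\la$ of probability at least $1-\la$ on which (\ref{nls}) has a solution in $C([0,\tau_*T];H^d(\R^d))$. For every $a$ and $\varphi\in{\cal S}(\R^{2d})$, we have
\[
\lim_{\la\to0}\ \sup_{0\le\tau\le\tau_*}\E\Big[1_{\cE_\la}\Big|\int\varphi\,\big(W_a[u(\tau T)]-f_a(\tau)\big)dXdp\Big|^2\Big]=0 .
\]
\end{theorem}

Thus, a single realization follows the kinetic equation. This is a consequence of a more precise statement: the field remains locally Gaussian, with the spectrum $f$. Let
\[
K_{ab}(\tau;x,x')=\delta_{b\bar a}\int e^{ip\cdot(x-x')}f_a\Big(\tau,\frac{x+x'}{2T},p\Big)\frac{dp}{(2\pi)^d}.
\]

\begin{theorem}\label{thm2}
Under the same assumptions, for every $r\ge1$ and $a_1,\dots,a_r$,
\[
\E\Big[1_{\cE_\la}\prod_{i=1}^ru_{a_i}(\tau T,x_i)\Big]-\sum_{\pi}\prod_{\{i,j\}\in\pi}K_{a_ia_j}(\tau;x_i,x_j)\to0
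\]
as $\la\to0$, uniformly in $\tau\in[0,\tau_*]$ and $x_1,\dots,x_r\in\R^d$. The sum is over the pairings of $\{1,\dots,r\}$.
\end{theorem}

The proof starts from an idea of Chen, Komorowski and Ryzhik \cite{CKR}, who studied the linear Schr\"odinger equation with a random potential. They took the power spectrum to be a superposition of Gaussians. Each oscillatory integral then becomes a determinant, which they bound by a triangular structure, with no logarithmic loss. We use modulated Gaussians, which span a space preserved by the nonlinear evolution. The determinant then serves twice. Its triangular structure bounds each diagram. In addition, the rank of its imaginary part shows which diagrams can be large, and this controls their number.

Several other ingredients come from the homogeneous theory. The cumulant expansion in time layers is that of \cite{DH3}. The principle that the large diagrams consist of ladders, up to a few defects, is due to Deng and Hani \cite{DH1,DH3}; our proof of it is by linear algebra instead of a counting algorithm. The control of the remainder through the linearized equation follows \cite{CG,DH1}.

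Section \ref{sec2} constructs an approximate solution and bounds its diagrams by determinants. Section \ref{sec3} contains the uniform bound on their sum. In Section \ref{sec4} we pass to the limit and prove the theorems. The remainder is estimated in Section \ref{sec5}.

Constants $C,c$ depend only on $d$ and on the system, unless a subscript indicates otherwise. How small $\la$ must be may depend on all the fixed parameters.

\section{A determinant bound for the diagrams}\label{sec2}

\subsection{The Duhamel expansion in layers}

The profile $z(t)=e^{it\omega}u(t)$ solves $\dot z=\la\cT_t(z,z,z)$. The map $\cT_t$ is symmetric and trilinear, and it is bounded on $H^s$ for $s>d/2$, uniformly in $t$.

Fix an integer $J$, to be chosen in (\ref{delta}), and set
\[
\delta=\tau_*/J,\qquad S=\delta T,\qquad T_j=jS,\qquad N=\lceil\log^2T\rceil .
\]
The interval $[T_j,T_{j+1}]$, $0\le j<J$, is the \emph{layer} $j$. We define the approximate profile by $U(0)=u(0)$ and, in the layer $j$, by
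\begin{equation}\label{U}
U=\sum_{n=0}^NU_{j,n},\qquad U_{j,0}=U(T_j),\qquad
U_{j,n}(t)=\la\!\!\sum_{n_1+n_2+n_3=n-1}\int_{T_j}^t\cT_s(U_{j,n_1},U_{j,n_2},U_{j,n_3})ds .
\end{equation}
The term $U_{j,n}$ is a sum over at most $7^n$ \emph{trees of the layer $j$}. These are ternary trees with $n$ vertices, whose times lie in the layer and increase towards the root, and whose leaves carry $U(T_j)$. We write
\[
\tilde u(t)=e^{-it\omega}U(t),\qquad W(t)=\E W[\tilde u(t)].
\]
The law of $U$ is invariant under $U\mapsto-U$ and $U_a\mapsto e^{im_a\theta}U_a$. Therefore, its odd cumulants vanish, and $\E\,U_aU_b=0$ unless $b=\bar a$.

The next proposition, proved in Section \ref{sec5}, allows us to work with $\tilde u$.

\begin{prop}\label{rem}
For $J$ as in (\ref{delta}) and small $\la$, with probability at least $1-\la$ the solution of (\ref{nls}) exists on $[0,\tau_*T]$ and satisfies $\sup_t\|u(t)-\tilde u(t)\|_{H^d}\le\la$.
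\end{prop}

\subsection{The diagrams}

Take $r$ trees of the layer $j$, with $r$ even, and propagate their values freely to a time $t$ of this layer. By the Leonov--Shiryaev formula \cite{LS}, their joint cumulant is a sum of products of cumulants of $U(T_j)$. The sum is over those partitions of the leaves that connect the $r$ trees.

A block of two leaves is not expanded further, and is called a \emph{line}. To a larger block we apply the same formula, since $U(T_j)$ is a sum of trees of the layer $j-1$. We continue down to the time zero, where only blocks of size two survive.

The result is a sum over \emph{diagrams}. A diagram consists of $r$ ternary trees with $n$ vertices in total, a layer for each vertex, a pairing of the leaves by lines, and a choice of the component indices. Each line carries one of the covariances $\sT_{-i\delta}W(T_i)$, $i\le j$, determined by the layers. The only diagram with $n=0$ is a single line, and we assume from now on that $n\ge1$.

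Attach the $r$ roots to an additional vertex $\infty$, with the time $t_\infty=t$ and the layer $j$. The tree edges and the lines form a graph $G$ with at most $4n$ edges, in which every vertex other than $\infty$ has degree four. The construction gives two properties.
\begin{itemize}
\item[(D1)] The graph $G-\infty$ is connected. The times $t_v$ increase along the tree path from any vertex to $\infty$.
\item[(D2)] For each $i\le j$, every connected component of the set of vertices in the layers below $i$ is attached to the rest of $G$ by at least four edges.
\end{itemize}
Indeed, the components in (D2) are the expansions of the blocks of size at least four of leaves $U(T_i)$. We let $\mathfrak D(n,r)$ be the set of all diagrams with these properties.

Each half-edge $h$ carries an index, hence a mass $m_h$. At a vertex coming from $\Gamma_{\bar aa_1a_2a_3}$, the indices are $\bar a,a_1,a_2,a_3$. The two halves of an edge have opposite masses.

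A \emph{flow} is a real function $P_h$ that takes opposite values on the two halves of each edge, and sums to zero at each vertex. Let $\cC$ be the space of flows. The tree edges form a spanning tree of $G$, so the values on the lines are integer coordinates on $\cC$. All determinants below are taken in integer bases. We define two quadratic forms on $\cC$:
\begin{equation}\label{B}
A(P)=\sum_eP_e^2,\qquad B(P)=\sum_vt_v\Omega_v(P)=\sum_e\eta_eP_e^2,\qquad \Omega_v(P)=\sum_{h\ \rm at\ \mathit v}\frac{P_h^2}{m_h}.
\end{equation}
Here, $v=\infty$ is included, and $\eta_e=(t_v-t_{v'})/m_h$ if $e$ joins $v$ to $v'$ and $h$ is its half at $v$. The central object is
\[
D=|\det(A+iB)|\ge\det A\ge1 .
\]

By (\ref{A}), the masses themselves form a flow, $g_h=m_h$. The associated bilinear forms satisfy
\begin{equation}\label{gal}
\Omega_v(g,P)=0\quad\hbox{for all $v$ and all $P\in\cC$.}
\end{equation}
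If a set of vertices is attached by exactly two edges, then the two outer half-edges have opposite masses, since $g$ is a flow. The second part of (\ref{A}) thus gives:
\begin{itemize}
\item[(D3)] The graph $G$ has no loops, and no set of vertices is attached to the rest by just two edges that end at the same vertex $v\ne\infty$.
\end{itemize}

\subsection{The Gaussian integrals}

We will use the identity
\begin{equation}\label{re}
{\rm Re}\,(A_1+iB)^{-1}=(A_1+BA_1^{-1}B)^{-1},
\end{equation}
valid for real symmetric matrices with $A_1>0$. It implies that
\begin{equation}\label{mono}
1\le\frac{|\det(A_2+iB)|}{|\det(A_1+iB)|}\le\frac{\det A_2}{\det A_1}\qquad\hbox{if }0<A_1\le A_2 .
\end{equation}
To see this, differentiate the logarithm along the segment from $A_1$ to $A_2$, and use that the matrix (\ref{re}) lies between $0$ and $A_1^{-1}$.

Fix the times of a diagram and remove the factor $\la^n$. Let $\cA$ be its contribution to the Wigner transform if $r=2$, and to the cumulant of the fields at the points $x_1,\dots,x_r$ if $r\ge4$. Let $F_\ell$ be the covariances on the $n+r/2$ lines.

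\begin{prop}\label{amp}
For $r=2$ we have $\|\cA\|\le C_1^nD^{-d/2}\prod_\ell\|F_\ell\|$. The same bound holds for $\|\cA\|'$, with the norm $\|\cdot\|'$ on any one of the lines. For $r\ge4$ it holds for $\sup_x|\cA|$.
\end{prop}

\noindent{\bf Proof.} By Fourier inversion, $F_\ell$ is a superposition, with the density $cVF_\ell$, of the functions
\[
\exp\{i\xi_\ell\cdot X+iy_\ell\cdot p-|p-k_\ell|^2/2\}.
\]
Fix these parameters. The two leaves of the line $\ell$ have the momenta $\pm P_\ell+\la^2\xi_\ell/2$, and we integrate over $P\in\cC\otimes\R^d$. The momentum on a tree edge $e$ is $P_e$ plus a constant. Hence, the total phase is $-B(P)/2$ plus a real affine function of $P$.

Let $A_0=\sum_\ell P_\ell^2$. For any $A_1\ge A_0$, any real $P_0$ and $z$, and with $z'=z-BP_0$, we have
\begin{equation}\label{gauss}
\Big|\int e^{-\frac12A_1(P-P_0)-\frac i2B(P)+i\langle z,P\rangle}dP\Big|
\le C^n|\det(A_1+iB)|^{-d/2}e^{-\frac12{\rm Re}\langle z',(A_1+iB)^{-1}z'\rangle}.
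\end{equation}
Now, $\det A_0=1$, while $\det A$ is the number of spanning trees of $G$, which is at most $2^{4n}$. Thus, (\ref{mono}) gives $|\det(A_1+iB)|\ge2^{-4n}D$. This proves the claim for $r\ge4$.

For $r=2$, the output has the frequency $\xi=\sum\xi_\ell$ in $X$. Its momentum variable is
\[
p=\sum{}'\pm P_\ell+\frac{\la^2}2\sum\pm\xi_\ell,
\]
where the first sum runs over the lines that join the two trees. To compute $V\cA$, we insert one more factor $e^{-iy\cdot p-|p-k|^2/2}$.

Completing the square in the real part produces a factor at most $e^{-c|k-k_*|^2/n}$, with $|k_*|\le\sum(|k_\ell|+|\xi_\ell|)$. What remains is an integral of the form (\ref{gauss}), with $A_1(g)\le Cn$. Since $Bg=0$, the identity (\ref{re}) and the Cauchy--Schwarz inequality give
\[
{\rm Re}\langle z',(A_1+iB)^{-1}z'\rangle\ge\frac{|\langle z,g\rangle|^2}{A_1(g)}\ge\frac cn|y-y_*|^2,
\]
for some $y_*$ independent of $y$. The integral over $k$ and $y$, with the weight $w(\xi,k)$, is therefore at most $C^nD^{-d/2}\prod w(\xi_\ell,k_\ell)$. It remains to integrate over the parameters, using Young's inequality in the variables $\xi_\ell$.~$\Box$

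\section{A uniform bound}\label{sec3}

The main step of the proof is the following estimate. The point is that $C_0$ does not depend on the number of layers. The time integral runs over the times that lie in the prescribed layers and obey (D1).

\begin{prop}\label{main}
There is $C_0$ with the following property. Fix $\tau_*$, $J$, $r$ and $\alpha$. For small $\la$, all $1\le n\le(\log T)^\alpha$ and all $t\le\tau_*T$, we have
\begin{equation}\label{unif}
\sum_{\mathfrak D(n,r)}\la^n\int D^{-1}\prod_{v\neq\infty}dt_v\le C_{J,r}(C_0\sqrt\delta)^n .
\end{equation}
For $r=2$, the bound also holds if the times of the top vertices of the trees are frozen at $t$ rather than integrated.
\end{prop}

All the diagrams that we will meet have at most $(CN)^{J+1}r$ vertices, so the restriction on $n$ is harmless. Note that any fixed power of $n$ is smaller than any positive power of $T$.

\subsection*{The time integrals}

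\begin{lemma}\label{box}
For each diagram, and any intervals $I_v$ of length at least one,
\[
\int_{\prod I_v}D^{-3/4}\prod_{v\neq\infty}dt_v\le C^n\prod_{v\neq\infty}|I_v|^{1/2}.
\]
\end{lemma}

\noindent{\bf Proof.} Split $\infty$ into a source, which keeps one of its edges, and a sink, which keeps the others. Join them by an auxiliary edge. The new graph is 2-connected. Indeed, $G-\infty$ is connected, and a component of $G-\infty-v$ not adjacent to $\infty$ would be attached to $v$ by exactly two edges, contrary to (D3).

By \cite{LEC}, the vertices of a 2-connected graph can be ordered, starting and ending with the two ends of a given edge, so that every other vertex has both an earlier and a later neighbor. Take such an order from the source to the sink, and let $\nu(v)\in\{1,2,3\}$ be the number of edges from $v$ to later vertices.

Let $\cC_v$ be the space of flows supported on the edges among $v$ and the later vertices, including the sink. Let $D_v$ be the modulus of the determinant of $A+iB$ on $\cC_v$. It does not depend on the times of the earlier vertices.

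Let $v'$ be the successor of $v$. The vertices after $v$ form a connected graph. Hence, $\cC_v/\cC_{v'}$ is identified, together with its integer lattice, with the space of values on the $\nu(v)$ forward edges that sum to zero. The time $t_v$ enters only through this quotient, and the Schur complement formula gives
\[
D_v=D_{v'}\,|\det(Z+it_v\Omega_v)| ,
\]
with $Z$ independent of $t_v$. The real part of $Z$ is at least the sum of the squares on the forward edges, so the last determinant has modulus at least one. For the same reason, $D\ge D_v$ for the first vertex $v$ after the source.

The last determinant is a polynomial in $t_v$ of degree $\nu(v)-1$. Indeed, in terms of the masses on the forward edges, its leading coefficient has the modulus
\[
\Big|\frac{m_1+m_2}{m_1m_2}\Big|\quad\hbox{if }\nu(v)=2,\qquad
\Big|\frac{m_1+m_2+m_3}{m_1m_2m_3}\Big|\quad\hbox{if }\nu(v)=3,
\]
and neither vanishes, by (\ref{A}). Thus, the integral of its modulus to the power $-3/4$ over $I_v$ is at most $|I_v|$, $C|I_v|^{1/4}$ or $C$, for $\nu(v)=1,2$ or $3$, respectively.

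Integrating the times in order, we get the bound $C^n\prod|I_v|^{(3-\nu(v))/2}$. The reversed order gives $C^n\prod|I_v|^{(\nu(v)-1)/2}$. We take the geometric mean of the two.~$\Box$

\subsection*{The classes}

Call two vertices of $G$ equivalent if they cannot be separated by deleting two edges. Since all degrees are even, every cut has an even number of edges. We recall the standard structure of the equivalence \emph{classes} \cite{DKL}.

Let $K$ be a class. Each component $L$ of $G-K$ is attached to $K$ by exactly two edges. Otherwise, some vertex of $L$ would have three edge-disjoint paths to $K$, and so would belong to $K$. Replace each component by a single edge, made of the two outer half-edges. We obtain the \emph{reduced graph} $\bar K$, which is 4-edge-connected or has one vertex. By (D3), every class that does not contain $\infty$ has at least two vertices. For such a class, the edge that replaces the component containing $\infty$ is its \emph{root edge}.

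Suppose that an edge $vv'$ of $\bar K$ replaces a component $L$ not containing $\infty$. The bridges of $L$ cut it into a \emph{string} of pieces $H_1,\dots,H_k$, each attached by two edges, at vertices $y_i$ and $y_i'$. The edges
\begin{equation}\label{string}
vy_1,\ \ y_1'y_2,\ \dots,\ \ y_k'v'
\end{equation}
belong to $G$. The vertices $y_i,y_i'$ lie in one class, and $y_iy_i'$ is its root edge. Every edge of $G$ between different classes appears in exactly one string, and so does every root edge.

Let $\bar G$ be the disjoint union of the reduced graphs. Define a form $\bar B$ on its flows by the formula (\ref{B}). A flow on $\bar K$ extends to a flow on $G$: on each component $L$, take the multiple of $g$ that matches the value on the corresponding edge. By (\ref{gal}), the vertices outside $K$ do not contribute to $B$ for such a flow, whatever the second argument is. Adding the extensions over all classes, we get a linear map $\iota$ with
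\begin{equation}\label{iota}
B(\iota P)=\bar B(P),\qquad |\iota P|\le Cn|P| .
\end{equation}
Here and below, norms and singular values refer to the Euclidean norm on the edges.

\subsection*{The clusters}

Fix the times. The \emph{length} of an edge $vv'$ of $\bar G$ is $|t_v-t_{v'}|$. Put $\kappa=\exp\sqrt{\log T}$, and consider the thresholds
\[
T^{9/10}\kappa^i,\qquad 1\le i\le\min\{5n,\sqrt{\log T}/20\}.
\]
By the pigeonhole principle, there is one of them, $\theta$, such that the number $\gamma$ of edges with length in $(\theta/\kappa,\theta]$ satisfies
\begin{equation}\label{gap}
\gamma\le Cn/\sqrt{\log T}.
\end{equation}
We take the first such threshold, and note that $T^{9/10}\le\theta\le T^{19/20}$.

An edge is \emph{short} if its length is at most $\theta$. The connected components of the short edges of $\bar G$ are the \emph{clusters}. Contracting them gives a graph $G'$, whose edges are the long edges of $\bar G$.

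A cluster is \emph{regular} if it has at most two vertices, does not contain $\infty$, and one of the following holds:
\begin{itemize}
\item[(i)] it is a whole class;
\item[(ii)] it contains no end of the root edge of its class, and its edges in $G'$ form two double edges, going to two other clusters.
\end{itemize}
The regular clusters of the second kind form \emph{chains}, whose ends are attached to irregular clusters. We introduce three numbers:
\begin{itemize}
\item $q$ is the number of vertices in the irregular clusters;
\item $b$ is the number of vertices in the clusters of size at least three;
\item $\rho$ is the number of singular values of $B$ larger than $T^{1/4}$.
\end{itemize}

\begin{lemma}\label{rank}
We have $q\le C(b+\rho+\gamma+r)$.
\end{lemma}

\begin{lemma}\label{count}
The number of pairs formed by a diagram in $\mathfrak D(n,r)$ and a set of short edges, that arise from some choice of the times with at most $q$ irregular vertices, is at most $C^n(2^Jn)^{C(q+r)}$.
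\end{lemma}

We first explain how these two lemmas give the uniform bound.

\subsection*{The proof of Proposition \ref{main}}

Fix $b$, $\rho$, the threshold $\theta$, the diagram and its short edges. We cover the corresponding set of times by boxes. For a vertex that forms a cluster by itself, $I_v$ is its layer. For any other vertex, $I_v$ belongs to a grid of intervals of length $\theta$. A cluster of $k\ge2$ vertices can be placed on the grid in at most $C^kS/\theta$ ways.

We have $D\ge T^{\rho/4}$ and $\la^2S=\delta$. Moreover, $k/2-1\ge k/6$ for $k\ge3$. Writing $D^{-1}=D^{-1/4}D^{-3/4}$ and applying Lemma \ref{box} to each box, we bound the contribution by
\[
T^{-\rho/16}(C\la\sqrt S)^n\prod_{\rm clusters,\ \mathit k\ge2}\Big(\frac\theta S\Big)^{k/2-1}\le(C\sqrt\delta)^n\,T^{-c(b+\rho)} .
\]
There are at most $5n$ thresholds. By (\ref{gap}) and Lemmas \ref{rank} and \ref{count}, the left side of (\ref{unif}) is at most
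\[
(C\sqrt\delta)^n\,(2^Jn)^{Cr+Cn/\sqrt{\log T}}\sum_{b,\rho\ge0}\big[(2^Jn)^CT^{-c}\big]^{b+\rho}.
\]
For small $\la$, the last sum is at most $2$, and $(2^Jn)^{C/\sqrt{\log T}}\le2$. Also, $(2^Jn)^{Cr}\le C_{J,r}2^n$. This proves (\ref{unif}).

The form $\Omega_v$ has bounded rank and norm. Hence, moving one time by at most one changes $D$ by a bounded factor. When we apply Lemma \ref{box}, a frozen time may therefore be replaced by an integral over a unit interval. This gives the last assertion.~$\Box$

\subsection*{The proof of Lemma \ref{rank}}

Suppose that $G'$ has $E'$ edges, $V'$ vertices and $c'$ components, and put
\[
\Delta=E'-2V'+2c'.
\]
A class that is a single cluster contributes a nonnegative amount to $\Delta$. Any other class is 4-edge-connected after the contraction, and it contributes
\[
2+\frac12\sum_{\rm its\ clusters}(\deg-4).
\]
Thus, there are at most $\Delta/2$ such classes, and their clusters of degree at least six have total degree at most $6\Delta$.

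Let $\nabla$ be the difference operator from functions on the clusters to the edges of $G'$. Consider the weighted Laplacian $L=\nabla^*\eta^{-1}\nabla$, with $\eta_e$ as in (\ref{B}). For $T^{1/3}\le\theta'\le\theta/\kappa$, let $\gamma(\theta')$ be the number of edges with length in $(\theta',\theta]$. We claim that
\begin{equation}\label{claim}
\Delta+\#\{\hbox{singular values of $L$ larger than }Cn^3\theta'/\theta^2\}\le\rho+\gamma(\theta') .
\end{equation}

By (\ref{iota}), the form $\bar B$ has at most $\rho$ singular values above $T^{1/3}$. Removing the short edges from $\bar B$ changes it by a form of rank at most $\gamma(\theta')$ plus a form of norm at most $C\theta'$. A flow on $G'$ extends linearly to $\bar G$, along spanning trees of the clusters, and its norm grows by a factor at most $Cn$. It follows that the form $\sum\eta_eP_e^2$ on the flows of $G'$ has at most $\rho+\gamma(\theta')$ singular values above $\mu=Cn^2\theta'$.

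The orthogonal complement of the flows is the range of $\nabla$. So there is a space of flows on $G'$, of dimension at least $E'-V'+c'-\rho-\gamma(\theta')$, on which
\[
\eta P=\nabla\psi+R,\qquad |R|\le\mu|P| ,
\]
with $\psi$ orthogonal to the locally constant functions. We have $|\eta_e|\ge c\theta\gg\mu$ and $\|\nabla\|\le C\sqrt n$. Hence, $|\psi|\ge c\theta n^{-1/2}|P|$. Since $\nabla^*P=0$, we get
\[
|L\psi|=|\nabla^*\eta^{-1}R|\le Cn\mu\theta^{-2}|\psi| .
\]
In addition, $L$ vanishes on the $c'$-dimensional space of locally constant functions. Counting the dimensions gives (\ref{claim}).

We use (\ref{claim}) twice. The choice $\theta'=\theta/\kappa$ gives $\Delta\le\rho+\gamma$.

Next, we estimate $\gamma(T^{1/2})$. At most $C(b+r)$ short edges lie in clusters that have three or more vertices or contain $\infty$. The others join the two vertices $v,v'$ of a cluster. If $v$ and $v'$ are joined by one edge, the cluster has degree six, and there are at most $\Delta$ such clusters. If they are joined by at least two edges, the flow $P$ around these two satisfies
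\[
|\bar B(P)|=|t_v-t_{v'}|\,\Big|\frac1{m_h}+\frac1{m_{h'}}\Big|\ge c|t_v-t_{v'}|,
\]
by (\ref{A}). These flows have disjoint supports, so at most $\rho$ of these clusters have $|t_v-t_{v'}|>T^{1/2}$. We conclude that $\gamma(T^{1/2})\le C(b+\rho+\gamma+r)$.

Now take $\theta'=T^{1/2}$. The threshold in (\ref{claim}) is then $o(1/T)$. If two clusters $x,y$ of degree four are joined by exactly one edge, then $|L_{xy}|\ge c/(\tau_*T)$. Among all such edges, we can select a fraction at least $1/25$, say $x_iy_i$, so that no two selected edges meet or are joined by an edge. The submatrix $(L_{x_iy_j})$ is diagonal. By (\ref{claim}), the number of such edges is at most $C(b+\rho+\gamma+r)$.

Finally, consider an irregular cluster that has at most two vertices and does not contain $\infty$. Its class has more than one cluster, and one of the following holds:
\begin{itemize}
\item it has degree at least six, or is adjacent to a cluster of degree at least six;
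\item it contains an end of the root edge, or its class has exactly two clusters;
\item it is joined by exactly one edge to another cluster of degree four.
\end{itemize}
The first two cases occur at most $C\Delta$ times, and the third has just been estimated.~$\Box$

\subsection*{The proof of Lemma \ref{count}}

\subsubsection*{The graphs}

List the classes in the depth-first order given by the strings. Their sizes, and the numbers of pieces in the strings, are $O(n)$ integers whose sum is $O(n)$. There are at most $C^n$ possibilities for these.

Within a class, list the irregular clusters and then the chains, each in its natural order. A half-edge at a regular cluster is joined to the same cluster, to a neighbor in the list, or to an irregular cluster. The first two cases leave a bounded number of choices. The at most $4q+r$ half-edges at irregular clusters have $O(n)$ choices each.

The trees, the indices, the root edges and the short edges are described by a bounded amount of information at each half-edge. Thus, apart from the layers, there are at most $C^nn^{C(q+r)}$ possibilities.

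\subsubsection*{The layers}

Fix $i\le j$. Call a vertex \emph{low} if its layer is below $i$, and \emph{high} otherwise. An edge \emph{crosses} $i$ if it joins a low vertex to a high one. By (D1), the tree path from a high vertex to $\infty$ is high.

We first count the crossings in $\bar G$. At most $C(q+r)$ edges meet an irregular cluster. Since $\theta<S$, a short edge crosses at most one $i$, and a regular cluster contains both low and high vertices for at most one $i$. Delete such mixed clusters from the chains. The chains, of which there are at most $C(q+r)$, break into segments.

In a segment, a run of high clusters cannot have low clusters on both sides. To see this, follow the tree path from a vertex of the run. Its successive vertices in the class $K$ are neighbors in $\bar K$, and the last of them is $\infty$ or an end of the root edge. It must therefore pass through one of the two neighboring clusters. So at most two double edges of a segment cross $i$. Summing over $i$, we find at most
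\[
Cn+CJ(q+r)
\]
crossings in $\bar G$.

Next, consider the edges (\ref{string}) of a string. We claim that between two of them that cross $i$, there is a root edge $y_ly_l'$ that crosses $i$. If not, take two consecutive crossing edges. The vertices $y_l,y_l'$ between them are all high or all low.

If they are high, the two outer ends are low, and the tree path to $\infty$ cannot leave. Suppose that they are low. The tree path from any vertex of $H_l$ passes through $y_l$ or $y_l'$, so these pieces are entirely low. Their union is then a low component attached by two edges, which (D2) forbids. This proves the claim.

The edges (\ref{string}), the root edges $y_ly_l'$ and the edge $vv'$ form a cycle, so an even number of them cross $i$. Together with the claim, this shows that
\begin{equation}\label{cross}
\#\{\hbox{edges of $G$ that cross $i$}\}\le2\,\#\{\hbox{edges of $\bar G$ that cross $i$}\}.
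\end{equation}
Hence, the differences of the layers along the $n$ tree edges add up to at most $Cn+CJ(q+r)$. These differences determine the layers, and there are at most $C^n2^{CJ(q+r)}$ ways to choose them.~$\Box$

\section{The kinetic limit}\label{sec4}

Let $M=1+\sup_{\tau\le\tau_*}\|f(\tau)\|$. We now choose $J$ so large that
\begin{equation}\label{delta}
C_0C_1M\sqrt\delta\le1/100 .
\end{equation}

\begin{prop}\label{limit}
As $\la\to0$, we have $\|W(\tau T)-f(\tau)\|\to0$, and $\|W(\tau T)\|'$ stays bounded. The cumulants of $\tilde u(\tau T)$ of order $r\ge4$ tend to zero. All this is uniform in $\tau\in[0,\tau_*]$ and in the spatial points.
\end{prop}

We argue by induction over the layers. Assume that, for all $i\le j$, we have $W(T_i)\to f(i\delta)$ in $\cX$, and that $\|W(T_i)\|'$ is bounded. For $j=0$, this is (\ref{init}). For small $\la$, all the lines then have norm at most $M$.

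Let $t$ be in the layer $j$. Since $d\ge2$, Propositions \ref{amp} and \ref{main} show that the diagrams with $n$ vertices contribute at most $C_{J,r,M}100^{-n}$ in total. The same argument bounds $\|W(t)\|'$. By dominated convergence, it is enough to find the limit for each fixed $n$.

\subsubsection*{Non-simple diagrams}

Fix a diagram, and split its time integral according to the order of the times. By Lemma \ref{box}, the region $D>R$ contributes at most $C_{G,M}R^{-1/4}$, uniformly in $\la$.

Let $vv'$ be an edge of $\bar K$, with $v\neq v'$. As $\bar K$ is 3-edge-connected, there are two cycles that share only this edge. Evaluating $\bar B$ on them and using (\ref{iota}), we get
\[
D\ge\|B\|\ge c_G|t_v-t_{v'}| .
\]
On the region $D\le R$, the times within each class therefore stay a bounded distance apart. The integrand is bounded, and the volume is $O(T^k)$, where $k$ is the number of classes that do not contain $\infty$. Each such class has at least two vertices. Thus, $\la^nT^k\to0$, unless $\{\infty\}$ is a class and all the other classes are pairs.

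If $r\ge4$, then $G-\infty$ is a connected set attached to $\infty$ by more than two edges, so $\{\infty\}$ is not a class. Letting $\la\to0$ and then $R\to\infty$, we obtain the assertion about the cumulants.

Let $r=2$, and suppose that the classes other than $\{\infty\}$ are pairs. If the two vertices of a pair lie in different layers, or are not consecutive in time, the volume is $O(T^{n/2-1})$, and the limit is again zero. Call the remaining ordered diagrams \emph{simple}. In a simple diagram, no edge of $\bar G$ crosses any $i$. By (\ref{cross}), all its vertices lie in the layer $j$.

\subsubsection*{Simple diagrams}

The two latest vertices of a simple diagram form a class. Removing them leaves six subtrees, some of which may be single leaves. They are grouped into three pairs, and the leaves of each pair are joined among themselves. Each pair is again a simple diagram or a line, and all its times precede those of the two removed vertices.

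Let $\cQ^\la_s[F]$ be the sum of the contributions $\cA$ of the two-vertex diagrams with the times $0$ and $s$, observed at $t_\infty=0$, with the covariance $F$ on all three lines. Consider the equation
\begin{equation}\label{closed}
F(\tau)=\sT_{\tau-j\delta}W(T_j)+\int_{j\delta}^\tau d\tau'\int_0^{(\tau-\tau')T}\sT_{\tau-\tau'}\cQ_s^\la[F(\tau')]\,ds .
\end{equation}
Its formal iteration generates a family of ordered diagrams of the layer $j$, each at most once. By the preceding paragraph, this family contains all the simple diagrams. The truncation in (\ref{U}) plays no role for fixed $n$, since $N\to\infty$. Hence, the terms of $W(\tau T)$ with $n$ vertices have the same limit as the corresponding term in the iteration of (\ref{closed}).

For a two-vertex diagram, $B$ is $s$ times a fixed form of rank two, so that $D\ge c(1+s^2)$. By Proposition \ref{amp}, the trilinear map $\cQ_s^\la$ has norm at most $C(1+s^2)^{-1}$ on $\cX$. It depends on $\la$ only through the shifts $\la^2\xi_\ell$ in the proof of that proposition. By dominated convergence, it converges strongly to its value $\cQ^0_s$ without the shifts, which acts at each $X$ separately.

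Let us compute $\cQ_s^0$. When the two vertices lie in different trees, there are $3!$ pairings and two orders of the times. With the factor $6^{-2}$ from (\ref{nls}), they give the term $f_1f_2f_3$ in (\ref{Q}), with the coefficient $1/3$. When one vertex is a child of the other, along the edge with the index $a_1$, there are again $3!$ pairings and two conjugate terms. The two couplings multiply to
\[
(-i\sigma_a)(-i\sigma_{a_1})\,\Gamma_{\bar aa_1a_2a_3}\Gamma_{a\bar a_1\bar a_2\bar a_3}=-\sigma_a\sigma_{a_1}|\Gamma_{\bar aa_1a_2a_3}|^2,
\]
and we get the term with $f_af_2f_3$. The edges $a_2$ and $a_3$ give the other two terms. Thus, $\cQ_s^0=\cQ_s$.

By induction on the order, each term in the iteration of (\ref{closed}) converges in $\cX$, uniformly in $\tau$, to the corresponding term in the Picard series of (\ref{wke}) with the data $f(j\delta)$. This series inherits the geometric bound above. Its sum solves (\ref{wke}), and equals $f$ by uniqueness. This closes the induction and proves Proposition~\ref{limit}.~$\Box$

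\subsection*{Proof of Theorems \ref{thm1} and \ref{thm2}}

The covariance of $\tilde u(\tau T)$ differs from $K(\tau)$ by at most $C\|W(\tau T)-f(\tau)\|$. Thus, Proposition \ref{limit} gives the conclusion of Theorem \ref{thm2} for $\tilde u$, without the indicator function. In particular, all the pointwise moments of $\tilde u$ are bounded.

Let $\cE_\la$ be the event in Proposition \ref{rem}. Its complement contributes $o(1)$ to the moments of $\tilde u$, by the Cauchy--Schwarz inequality. On $\cE_\la$, we have $|u-\tilde u|\le C\la$. Theorem \ref{thm2} follows.

The integral of $\varphi W_a[u]$ is the integral of $u_a(TX+y/2)u_{\bar a}(TX-y/2)$ against an integrable function of $(X,y)$. Apply Theorem \ref{thm2} with $r=2$ and $r=4$. The pairings that join two different values of $X$ tend to zero. Indeed, the set $\{f(\tau):\tau\le\tau_*\}$ is compact in $\cX$, so $K(\tau;x,x')\to0$ uniformly as $|x-x'|\to\infty$. This gives Theorem~\ref{thm1}.~$\Box$

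\section{Proof of Proposition \ref{rem}}\label{sec5}

By Proposition \ref{limit}, the lines in all the layers satisfy the bounds used in Section \ref{sec4}. In this section, operator norms are taken on $H^d$, regarded as a real Hilbert space. All powers $T^C$ are polynomial losses, whose exponents increase from line to line.

\subsubsection*{The size of the trees}

Let $Y$ be the value of a tree of one layer, with $1\le n\le CN$ vertices. Its top time may be frozen, and its times may be restricted to any measurable set. We have
\[
\E\|Y\|_{H^{2d+2}}^2\le CT^d\|\E W[Y]\|',
\]
and all the diagrams on the right side have at least $2n$ vertices. Propositions \ref{amp} and \ref{main} give
\begin{equation}\label{tree}
\E\|Y\|^2_{H^{2d+2}}\le T^{C}100^{-2n}.
\end{equation}

We also need the linear operator $Y(\cdot)$ obtained by leaving one leaf free. Let $\Pi$ be the projection on the frequencies $|p|\le\Lambda$, with $\Lambda\ge2$. Insert at the free leaf an independent stationary Gaussian field $\phi$, with the spectrum $e^{-|p|^2/(2\Lambda^2)}$. The second moment of $Y(\phi)$ is a squared Hilbert--Schmidt norm, and it dominates $c\|Y\Pi\|^2$.

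The spectrum of $\phi$ is a superposition of the Gaussians $e^{-|p-k|^2/2}$, with $\xi=y=0$ and with the weighted mass at most $C\Lambda^{C}$. The proof of Proposition \ref{amp} applies, with the norm $\|\cdot\|'$ on one of the other lines. Hence,
\begin{equation}\label{hole}
\E\|Y\Pi\|^2\le(\Lambda T)^{C}100^{-2n}.
\end{equation}
There are at most $21^n$ trees with $n$ vertices and a marked leaf, so both bounds can be summed over the trees.

The residual ${\cal R}=\la\cT_t(U,U,U)-\dot U$ is a sum of trees with more than $N$ vertices and a frozen top time. By (\ref{tree}) and Markov's inequality, outside an event of probability $\la/2$ we have
\begin{equation}\label{good}
\|U(0)\|_{H^{2d+2}}+\int_0^{\tau_*T}\|\dot U\|_{H^{2d+2}}dt\le T^C,\qquad \int_0^{\tau_*T}\|{\cal R}\|_{H^d}dt\le T^C2^{-N}.
\end{equation}
We work on this event.

\subsubsection*{The linearized equation}

Fix a layer. Let ${\cal V}(t)=3\la\cT_t(U,U,\cdot)$, so that $\|{\cal V}(t)\|\le T^C$. Let $\Phi(t,s)$ be the propagator of $\dot\zeta={\cal V}\zeta$, and let $\Theta$ be the supremum of $\|\Phi(t,s)\|$ over $s\le t$ in the layer. We claim that $\Theta\le T^C$, outside a further event of probability $\la/(2J)$.

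We start with the high frequencies. The entries of ${\cal V}(t)$ have the form $e^{it\omega_a}F(t)e^{-it\omega_{a'}}$. Here, $F$ is quadratic in $\tilde u$, and $m_a\neq m_{a'}$, by (\ref{A}). By (\ref{good}), both $\sup_t\|F\|_{H^{2d}}$ and $\int\|\partial_tF\|_{H^{2d}}dt$ are at most $T^C$.

The frequencies $|k|\ge c\Lambda$ of $F$ give an operator of norm at most $T^C/\Lambda$. For $|k|\le c\Lambda$ and $|p|\ge\Lambda$, with $\Lambda$ large, we have
\[
|\omega_a(p+k)-\omega_{a'}(p)|\ge c\Lambda^2,
\]
and we integrate by parts in time. It follows that
\[
Z(t)=\int_s^t{\cal V}(t')(1-\Pi)dt'\qquad\hbox{satisfies}\qquad\|Z(t)\|\le T^C/\Lambda .
\]
Another integration by parts gives
\[
\Phi(t,s)(1-\Pi)=1-\Pi+Z(t)+\int_s^t\Phi(t,t'){\cal V}(t')Z(t')dt'.
\]
Choosing $\Lambda$ to be a large power of $T$, we get
\begin{equation}\label{high}
\|\Phi(t,s)(1-\Pi)\|\le2+\Theta/16 .
\end{equation}

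For the low frequencies, expand $\Phi(t,s)$ in its Dyson series and substitute (\ref{U}). Each term is a tree with a marked leaf, and the times on the path to this leaf lie in $[s,t]$. Let $\tilde\Phi$ be the sum of the terms with at most $N$ vertices. Then $R={\cal V}\tilde\Phi-\partial_t\tilde\Phi$ is a sum of such trees with between $N+1$ and $3N+1$ vertices and a frozen top time, and
\[
\Phi(t,s)\Pi=\tilde\Phi(t,s)\Pi+\int_s^t\Phi(t,t')R(t',s)\Pi\,dt'.
\]
Take a grid in the layer, with a spacing $T^{-C}$ so fine that $\|\Phi\|\le2$ on each of its intervals. By (\ref{hole}) and a union bound, outside an event of probability $\la/(2J)$ we have
\[
\|\tilde\Phi(t,s)\Pi\|\le T^C,\qquad \int_s^t\|R(t',s)\Pi\|dt'\le T^C2^{-N}\le\frac1{16},
\]
for all grid points $s\le t$. Together with (\ref{high}), this gives $\Theta\le4(T^C+\Theta/8)$, and the claim follows.

\subsubsection*{The nonlinear equation}

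Composing the $J$ layers, we see that with probability at least $1-\la$, the bounds (\ref{good}) hold and $\|\Phi(t,s)\|\le T^{CJ}$ for all $0\le s\le t\le\tau_*T$. The difference $\zeta=z-U$ vanishes at $t=0$ and solves
\[
\dot\zeta={\cal V}\zeta+{\cal R}+3\la\cT_t(U,\zeta,\zeta)+\la\cT_t(\zeta,\zeta,\zeta).
\]
As long as the solution exists and $\zeta_*(t)=\sup_{s\le t}\|\zeta(s)\|_{H^d}\le1$, Duhamel's formula gives
\[
\zeta_*(t)\le T^{CJ}\big(2^{-N}+\zeta_*(t)^2\big).
\]
Since $2^{-N}$ is smaller than any power of $1/T$, continuity yields $\zeta_*(t)\le2T^{CJ}2^{-N}\le\la$. The $H^d$ norm of the solution thus stays bounded, and the solution extends to $[0,\tau_*T]$.~$\Box$

\end{document}
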